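# Unitary branching laws for subgroups of real rank one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let π be an irreducible unitary representation of a real reductive group G, and let G′ be a reductive subgroup of real rank one. We determine the multiplicity in π|G′ of every irreducible representation that is not square integrable, in terms of the Jacquet module of π. For every pair (G,G′) with finite multiplicities we then prove a character formula. Together these results reduce the whole branching law of π to the tempered case.

As applications we decompose all complementary series of all rank one groups under all rank one subgroups, all irreducible unitary representations of SO₀(n+1,1) under SO₀(n,1), and all tensor products of complementary series of SO₀(n+1,1). In the first case the non-tempered spectrum is given entirely by differential symmetry breaking operators.

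## 1. Introduction

What does a unitary representation become when it is restricted to a noncompact subgroup? For holomorphic discrete series and symmetric pairs of holomorphic type the restriction is discrete. Kobayashi and Pevzner [KP] construct, in split rank one, the differential operators onto its summands. They also observe [KP, Section 10] that the same operators give discrete summands of the spherical complementary series of O(n+1,1), whose restriction to O(n,1) has continuous spectrum.

There are now general criteria for discrete decomposability [Ki], but discretely decomposable restrictions are exceptional. For the others, methods that compute the branching law are known only in special cases; see [Ko, Section 1].

**Question 1.** Can the decomposition of π|G′ be computed from algebraic data attached to π? Which part of it comes from differential operators?

We treat this question when G′ has real rank one. Subgroups of higher rank are not considered.

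**Earlier work.** Tensor products for SL(2,ℝ) were decomposed by Pukánszky and Repka [Re]. For larger groups of rank one, the closest results on non-tempered representations are the following.

- Some discrete summands were constructed in [SV, KS, KP, MØZ, Z1, Z2].
- Möllers and Oshima [MO] decomposed the spherical complementary series of O(n+1,1).
- Weiske [We] treated O(n+1,1) ↓ O(n,1) for the representations realized on differential forms.
- Penedones, Salehi Vaziri and Sun [PSS] studied tensor products for the de Sitter group by means of characters and numerical computation.

Earlier instances of our methods include the detection of a summand by leading asymptotics [HL, BC], and its construction by boundary values [NO]. The deformation of standard modules to tempered ones is modelled on [ALTV].

**Normal derivatives and the discrete spectrum.** Let G be a connected linear reductive group with Cartan involution θ and maximal compact subgroup K. Let G′ be a closed connected θ-stable subgroup that is an almost direct product of a simple group of real rank one and a compact group. Put K′ = K∩G′.

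Let P′ = MAN be a minimal parabolic subgroup of G′, with $A=\{a_t=\exp tH\}$. Put $\rho=\frac12\operatorname{tr}(\operatorname{ad}H|_{\mathfrak n})$, and let w be the nontrivial Weyl group element. We write I(σ,ν) for the normalized principal series induced from $\sigma\otimes e^{\nu t}$, and set

$$\mathcal I(\sigma)=\int_{y>0}^{\oplus}I(\sigma,iy)\,dy .$$

An M-type σ is called *critical* if wσ ≅ σ and I(σ,0) is irreducible.

Let $\bar{\mathfrak u}$ be the sum of the negative eigenspaces of ad H in 𝔤. For a Harish-Chandra module V of G, let $J_\nu(V)$ be the generalized (ν−ρ)-eigenspace of H in $V/\bar{\mathfrak u}^kV$, for k large. We call ν an *exponent* of V if $J_\nu(V)\ne0$. Put

$$V_0=\{v\in V:\ K'v\text{ maps to zero in }J_\nu(V)\text{ whenever }\operatorname{Re}\nu\ge0\},\qquad V^\flat=V/V_0 .$$

The quotient $V^\flat$ is a (𝔤′,K′)-module. For a complementary series of a rank one group it is a module of normal derivatives along G′/P′.

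**Theorem A.** *Let π be any irreducible unitary representation of G, with Harish-Chandra module V. Then*

$$\pi|_{G'}\simeq\bigoplus_{\sigma\in\widehat M}m_\pi(\sigma)\,\mathcal I(\sigma)\ \oplus\ \bigoplus_{\tau\in\widehat{G'}}m_\pi(\tau)\,\tau, \tag{1.1}$$

*with multiplicities in ℕ∪{∞} and $m_\pi(w\sigma)=m_\pi(\sigma)$. Moreover:*

1. *If τ is neither a discrete series nor I(σ,0) with σ critical, then $m_\pi(\tau)$ is the multiplicity of τ as a composition factor of $V^\flat$.*
2. *If σ is critical, then $m_\pi(I(\sigma,0))$ is the rank of H+ρ on $\operatorname{Hom}_M(\sigma,J_0(V))$.*
3. *Let Re ν ≥ 0. Unless ν = 0 and σ is critical,*
$$[J_\nu(V):\sigma]=\sum_\tau m_\pi(\tau)\,[J_\nu(\tau):\sigma].$$

Suppose next that G is simple of real rank one, with principal series $I_G(\varsigma,s)$ and with $\rho_G>\rho$. Normalize H so that its least positive eigenvalue on 𝔤 is 1. Let $S_k$ be the subspace of weight −k in the symmetric algebra $S(\bar{\mathfrak u}/\bar{\mathfrak n})$.

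**Theorem B.** *For every complementary series $I_G(\varsigma,s)$, s > 0,*

$$I_G(\varsigma,s)|_{G'}\simeq I_G(\varsigma,0)|_{G'}\ \oplus\bigoplus_{0\le k<s-\rho_G+\rho}I(\varsigma\otimes S_k,\ s-\rho_G+\rho-k).$$

*Each I(σ,ν) in the last sum is irreducible, and the projection onto it is a differential symmetry breaking operator.*

**A character formula.** Let G again have arbitrary rank, and let Y be its real flag manifold. Consider the condition

$$P'\text{ has an open orbit on }Y. \tag{FM}$$

By [KO], it characterizes the pairs for which all spaces of symmetry breaking operators are finite-dimensional. It holds for the identity components of the following symmetric pairs [KM], where 𝔽 = ℝ, ℂ or ℍ.

| G | G′ |
|---|---|
| U(n+1,1;𝔽) | U(m+1,1;𝔽) × U(n−m;𝔽) |
| F₄₍₋₂₀₎ | Spin(8,1) |
| SO(n,1) × SO(n,1) | SO(n,1) |
| U(n,2;𝔽) | U(n,1;𝔽) × U(1;𝔽) |
| SO(2n,2) | U(n,1) |

Under (FM), each $J_\nu(V)$ has finite M-multiplicities (Lemma 5.1). Define integers $c_\pi(\sigma,\nu)$ by

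$$\sum_{\sigma,\nu}c_\pi(\sigma,\nu)[\sigma]x^\nu=\Big(\sum_\nu[J_\nu(V)]x^\nu\Big)\sum_i(-1)^i[\textstyle\bigwedge^i\bar{\mathfrak n}], \tag{1.2}$$

where a subspace of H-weight −k in $\bigwedge\bar{\mathfrak n}$ carries the factor $x^{-k}$. These integers depend only on the character of π. Let 𝒯 be the set of irreducible tempered representations of G′ that are not square integrable.

**Theorem C.** *Assume (FM). There are unique additive functions $E\mapsto m_E(\sigma)$ and $E\mapsto e_E(\tau)$ on the Harish-Chandra modules of G, indexed by the M-types σ and the discrete series τ of G′, with the following property. If $E=\operatorname{Ind}_Q^G(\delta\otimes e^\lambda)$ is parabolically induced, with δ tempered and λ arbitrary, then $m_E(\sigma)$ and $e_E(\tau)$ are the multiplicities of $\mathcal I(\sigma)$ and τ in $\operatorname{Ind}_Q^G(\delta\otimes1)|_{G'}$.*

*For every irreducible unitary π with Harish-Chandra module V we have $m_\pi(\sigma)=m_V(\sigma)$, and*

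$$\sum_{\tau\in\widehat{G'}}m_\pi(\tau)[\tau]\ \equiv\sum_{\tau\ \mathrm{discrete\ series}}e_V(\tau)[\tau]+\sum_{\sigma,\ \operatorname{Re}\nu>0}c_\pi(\sigma,\nu)[I(\sigma,\nu)] \tag{1.3}$$

*in the Grothendieck group of G′ modulo the span of 𝒯.*

The identity is read separately at each infinitesimal character. It determines $m_\pi(\tau)$ for τ ∉ 𝒯, and Theorem A determines the rest. The coefficients may be negative. For example, for the trivial representation and G′ = SO₀(2,1), the identity reads $[\mathbf 1]=[I(\mathbf 1,\rho)]-[D^+]-[D^-]$.

Theorem C takes tempered branching laws as its input. For SO₀(n+1,1) ↓ SO₀(n,1) we work these out as well, and Theorem 7.1 gives the branching law of every irreducible unitary representation. Remark 6.5 explains how to obtain the input for SU(n+1,1). Tensor products are treated in Theorem 8.1.

Notation: ℕ = {0,1,2,…}.

## 2. Setting: Jacquet modules and matrix coefficients

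Let Ω be the Casimir element of 𝔤′, normalized so that it acts on I(σ,ν) by $\nu^2+\omega_\sigma$, with $\omega_\sigma$ real.

**Fact 2.1** (Casselman; see [HS1, HS2], and [YD] for non-minimal parabolic subgroups).

1. *$J_\nu$ is an exact functor to Harish-Chandra modules of the centralizer $Z_G(A)$. A given V has finitely many exponents in each right half-plane.*
2. *For $v\in V$ and $v'\in V^\vee$ there is an asymptotic expansion, as t → +∞,*
$$e^{\rho t}\langle a_tv,v'\rangle\sim\sum_\nu e^{\nu t}\,b_\nu(t;v,v').$$
*Each $b_\nu$ is a polynomial in t, of degree bounded independently of v and v′. The map $v\mapsto b_\nu(0;v,\cdot)$ has the same kernel as $V\to J_\nu(V)$.*
3. *If G has real rank one, then, with the convention of (1.2),*
$$\sum_\nu[J_\nu(I_G(\varsigma,s))]x^\nu=\big([\varsigma]x^{s}+[w\varsigma]x^{-s}\big)\,x^{\rho-\rho_G}\,[S(\bar{\mathfrak u})]. \tag{2.1}$$

In the realization $I_G(w\varsigma,-s)$, the first term of (2.1) is given by Taylor expansion at the point of Y fixed by $\exp\bar{\mathfrak u}$. So if Re s > 0 and Re ν ≥ 0, the space $J_\nu(I_G(w\varsigma,-s))$ consists of Taylor coefficients. By exactness we obtain, for G of rank one and in particular for G = G′:

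$$H\text{ acts semisimply on }J_\nu(V)\text{ if }V\text{ is irreducible and non-tempered and }\operatorname{Re}\nu\ge0. \tag{2.2}$$

Recall also that an irreducible representation of G′ is tempered if and only if all its exponents have Re ν ≤ 0. It is square integrable if and only if they all have Re ν < 0.

The action of $\bar{\mathfrak n}$ lowers exponents, and $\mathfrak g'=\bar{\mathfrak n}+\mathfrak a+\mathfrak k'$. Hence $V_0$ is a (𝔤′,K′)-submodule.

The same decomposition describes the action of Ω on leading terms. Suppose that v has M-type σ, and that no coefficient $\langle a_tkv,v'\rangle$ with k ∈ K′ has an exponent of real part greater than Re ν. Then

$$b_\nu(t;\Omega v,v')=\big((\tfrac d{dt}+\nu)^2+\omega_\sigma\big)\,b_\nu(t;v,v'). \tag{2.3}$$

This holds for any pair of (𝔤′,K′)-modules whose matrix coefficients have such expansions.

**Fact 2.2** ([HC, KSt]). *Let u and u′ be unit vectors in a fixed finite sum of K′-types of I(σ,iy). Uniformly for t ≥ 0 and real y ≠ 0, we have $e^{\rho t}\langle a_tu,u'\rangle=O(1+t)$ and*

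$$e^{\rho t}\langle a_tu,u'\rangle=\gamma_+(y)e^{iyt}+\gamma_-(y)e^{-iyt}+O\big((1+|y|)^Ce^{-\varepsilon t}\big).$$

*The coefficients $\gamma_\pm$ vanish unless u has a component of M-type σ or wσ. They are bounded if σ is not critical, and are $O(1+|y|^{-1})$ if σ is critical. In the critical case $J_0(I(\sigma,0))\simeq\sigma\oplus\sigma$, and H+ρ is nonzero on this space.*

## 3. The spectrum that is not square integrable

In this section we prove Theorem A. Let π and V be as in that theorem.

**Lemma 3.1.** *For every v ∈ V there is a nonzero polynomial p with $p(\Omega)v\in V_0$.*

*Proof.* Consider the exponents ν of largest real part that occur for the vectors in K′v. Apply $\prod(\Omega-\nu^2-\omega_\sigma)^d$, where the product runs over these ν and the M-types σ in the span of K′v. By (2.3), these exponents disappear when d is large. The resulting vector still lies in V, which has finitely many exponents with Re ν ≥ 0. So finitely many repetitions suffice. ∎

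**Lemma 3.2.** *The decomposition (1.1) holds. Each v ∈ V has nonzero components in only finitely many discrete isotypic summands.*

*Proof.* If $v\in V_0$, the function $\langle\pi(g)v,v\rangle$ is $O(e^{-(\rho+\varepsilon)t})$ on $K'a_tK'$, so it lies in L²(G′). By Godement's theorem, v generates a subrepresentation of L²(G′).

For general v, Lemma 3.1 therefore shows that the spectral measure of v is absolutely continuous with respect to Plancherel measure, away from the zeros of p(Ω). Only finitely many irreducible representations have a given K′-type and a given Casimir eigenvalue. Only finitely many discrete series have a given K′-type. It remains to show that the multiplicity m(σ,y) of I(σ,iy) is almost everywhere constant in y ∈ ℝ.

Write $v(y)\in I(\sigma,iy)\otimes\mathbb C^{m(\sigma,y)}$ for the components of v with respect to Plancherel measure. For $v,v'\in V_0$, contract $v(y)\otimes\overline{v'(y)}$ over the multiplicity space. By the Plancherel theorem, the result is the Fourier transform of $\langle\pi(\cdot)v,v'\rangle$ at I(σ,iy). The decay estimate above makes it analytic in y.

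By Lemma 3.1, the components of a countable basis of $V_0$ span a dense subspace of almost every fibre. Thus m(σ,y) is almost everywhere the rank of a countable matrix of analytic functions. Such a rank is constant outside a countable set. Finally, I(σ,iy) ≅ I(wσ,−iy) gives the w-invariance. ∎

Write $v=v_c+v_2+v_d$ for the components of v in the continuous part, the discrete series part, and the remaining discrete part. The matrix coefficients of $v_2$ and $v_d$ are finite sums of matrix coefficients of irreducible representations. Hence $\langle a_tv_c,v'_c\rangle$ has an expansion as in Fact 2.1. We denote its coefficients by $b^c_\nu$.

**Lemma 3.3.** *Let v have M-type σ, and let Re ν ≥ 0. Then $b^c_\nu(t;v,v')=0$, unless ν = 0 and σ is critical. In that case $b_0^c$ is constant in t.*

*Proof.* The function $f(t)=e^{\rho t}\langle a_tv_c,v'_c\rangle$ is a finite sum of integrals, over y, of the functions in Fact 2.2. The densities are integrable against every power of y, because v is smooth. Dominated convergence gives f(t) = o(t). So there is no exponent with Re ν > 0, and the coefficients on the imaginary axis are constant in t.

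If σ is not critical, the Riemann–Lebesgue lemma gives f(t) = o(1), and these coefficients vanish.

If σ is critical, replace v by $(\Omega-\omega_\sigma)v$. This multiplies the density of the series σ by −y², so the Riemann–Lebesgue lemma applies again. By (2.3), $\nu^2b^c_\nu=0$ for Re ν = 0. ∎

*Proof of Theorem A.* The image $V_d$ of $v\mapsto v_d$ is a submodule of a completely reducible module, and is dense in the corresponding Hilbert space. Thus

$$V_d=\bigoplus_\tau\tau_{K'}\otimes\mathcal M_\tau,\qquad\dim\mathcal M_\tau=m_\pi(\tau),$$

where τ ranges over the representations that are not square integrable.

Let $V_1$ be the kernel of $V\to V_d$. We have $V_0\subset V_1$, since vectors of $V_0$ generate subrepresentations of L²(G′). By Lemma 3.3, the only exponent of $V_1$ with Re ν ≥ 0 is 0. The image of $V_1$ in $J_0(V)$ has only critical M-types and is killed by H+ρ. The map $V_1\to J_0(V)$ also kills $\bar{\mathfrak n}V_1$.

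Frobenius reciprocity now embeds $V_1/V_0$ in a direct sum of modules I(σ,0) with σ critical. Statement (1) follows from the exact sequence

$$0\to V_1/V_0\to V^\flat\to V_d\to0. \tag{3.1}$$

Let (σ,ν) be as in (3). By Lemma 3.3, on vectors of M-type σ the form $b_\nu$ is pulled back from $V_d$. There it is the orthogonal sum of the forms $b_\nu$ of the various τ, tensored with the inner products of the $\mathcal M_\tau$. Divide by the kernel and apply Fact 2.1(2) to both groups. We obtain

$$J_\nu(V)\simeq\bigoplus_\tau J_\nu(\tau)\otimes\mathcal M_\tau\quad\text{on σ-isotypic components}. \tag{3.2}$$

This proves (3).

For critical σ, the same argument applies to the coefficient of t in $b_0$, which is the form $b_0(0;(H+\rho)v,v')$. By (2.2), non-tempered τ contribute nothing to it. Among tempered τ, only I(σ,0) contributes. By Fact 2.2, each copy contributes rank one. This proves (2). ∎

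## 4. Restriction of complementary series

*Proof of Theorem B.* Realize $\pi=I_G(\varsigma,s)$ as $I_G(w\varsigma,-s)$, on sections of a bundle 𝒱 over Y. Let Z = G′/P′ ⊂ Y, and put $\nu_k=s-\rho_G+\rho-k$.

**Step 1. The part that is not square integrable.** Give the coordinates on the open Bruhat cell their H-weights. By the discussion following (2.1), $V^\flat$ is the module of K′-finite jets along Z of weighted order at most $s-\rho_G+\rho$. All such jets occur, because K-finite sections are dense and the K′-isotypic spaces of jets are finite-dimensional.

The graded piece of order k in the module of jets is $I(w(\varsigma\otimes S_k),-\nu_k)$. By (3.2), the module of jets with $\nu_k>0$ is a quotient of $V_d$, so it is completely reducible. For ν > 0, the module I(wσ,−ν) has a unique irreducible submodule. Each such module that occurs is therefore irreducible, and isomorphic to I(σ,ν). By Theorem A(1), these give the last sum in Theorem B.

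Suppose that $\nu_k=0$ for some k. For non-critical σ, compute both sides of Theorem A(3) at ν = 0, using (2.1) and Theorem A(1). The right side exceeds the left by $[\varsigma\otimes S_k:w\sigma]$, so this number is zero. Thus all M-types of $\varsigma\otimes S_k$ are critical. By (2.2) and Theorem A(2), they produce no summand.

Now let T be the projection onto one of the summands I(wσ,−ν). Compose T with evaluation at the point of Z fixed by $\exp\bar{\mathfrak u}$. By (3.2), this functional factors through $J_\nu(V)$, so it is a Taylor coefficient at that point. By equivariance, T is a differential operator.

**Step 2. The open part.** The Knapp–Stein operator $I_G(\varsigma,s)\to I_G(w\varsigma,-s)$ has an integrable kernel on K, and so is bounded on L². Consequently the unitary norm on $I_G(w\varsigma,-s)$ dominates a multiple of the L² norm. The Hilbert space ℋ of π thus embeds in L²(Y,𝒱).

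Let ℋ₁ be the closure of $C_c^\infty(Y\setminus Z,\mathcal V)$ in ℋ. The action of G′ on Y∖Z is proper, as one sees from the nearest point projection to G′/K′. Hence Y∖Z has an invariant positive density. A power of this density identifies 𝒱, over Y∖Z, with the bundle for s = 0.

Both ℋ₁ and the Hilbert space of $I_G(\varsigma,0)$ now embed in the distribution sections over Y∖Z. The identity on compactly supported smooth sections therefore closes to an injective intertwining operator between them, with dense domain and range. Its polar decomposition gives $\mathcal H_1\simeq I_G(\varsigma,0)|_{G'}$. By properness, this representation is contained in a multiple of L²(G′).

**Step 3. Nothing else occurs.** A K′-finite vector of $\mathcal H_1^\perp$ defines a distribution supported on Z. It is therefore finite under the centre of U(𝔤′), and so $\mathcal H_1^\perp$ is a discrete sum. It remains to exclude a discrete series $\tau\subset\mathcal H_1^\perp$.

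The projection V → τ factors through the jets of some minimal order k. So τ is a quotient of some $I(w\sigma,-\nu_k)$. By Hermitian duality it embeds in $I(w\sigma,\nu_k)$, and therefore has the exponent $-\nu_k$.

Square integrability forces $\nu_k>0$. Then τ is a quotient of $V^\flat$, which contradicts (3.1). ∎

## 5. Orbits on the flag manifold

In this section and the next we assume (FM).

**Lemma 5.1.** *Suppose that G′ is not transitive on Y, and let Z be the union of its non-open orbits.*

1. *The generic K′-orbits have codimension one. The set Z is a nonempty finite union of K′-orbits, each of which is a G′-orbit.*
2. *Each orbit in Z contains a point y with stabilizer $M_yAN$, where $M_y\subset M$. On the normal space at y, the group N acts trivially and $a_t$ acts by $e^{-\kappa t}$, with κ > 0.*
3. *The number κ and the codimension q are the same for all orbits in Z. So is the character of A on the fibre at y of any given principal series bundle.*
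4. *For every Harish-Chandra module V, the spaces $J_\nu(V)$ have finite M-multiplicities.*

*Proof.* (1) Let y₀ lie in an open P′-orbit. As t → ∞, the subspace $\operatorname{Ad}(a_t)\mathfrak k'$ tends to 𝔪+𝔫. So for large t the K′-orbit of $a_t^{-1}y_0$ has codimension at most one.

Thus K′ acts with cohomogeneity one. A compact normal geodesic segment meets every orbit, and every slice representation is irreducible. The set Z is a proper K′-stable analytic subset, so it meets that segment in finitely many points. It is nonempty because Y is connected. Since G′ is connected, it preserves each component of Z.

(2) By Borel's fixed point theorem for split solvable groups, AN fixes a point y in each compact orbit. The stabilizer of y is amenable and contains AN, so it lies in P′.

The normal space is irreducible under $M_y$. Hence N acts trivially on it, and $a_t$ acts by a scalar $e^{-\kappa t}$. The conormal space embeds in 𝔤* as a space of N-fixed vectors of weight κ. Since 𝔤* is a finite-dimensional G′-module, κ ≥ 0.

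Suppose κ = 0. The component of the fixed point set $Y^A$ through y is then not contained in Z, so it contains a point y′ of an open orbit. We have $(T_{y'}Y)^A=(\mathfrak m+\mathfrak a)y'=\mathfrak my'$. So the orbit of y′ under the identity component of M is open and compact in $Y^A$. It is therefore the whole component, and contains y. This is a contradiction.

(3) By (2), A has no positive weight on $T_yY$. So the minimal parabolic subgroup of G corresponding to y lies in the parabolic subgroup defined by H. All such minimal parabolic subgroups are conjugate under $Z_G(A)$. The actions of A on $T_yY$ and on the fibre are thus independent of y.

The nonzero weights on $T_yY$ are those of $\bar{\mathfrak n}$, together with −κ repeated q times. They determine κ and q.

(4) The orbit $Z_G(A)y$ is the flag manifold of $Z_G(A)$. Its tangent space is $(T_yY)^A=\mathfrak my$, so M is transitive on it. The claim follows from the subrepresentation theorem for $Z_G(A)$. ∎

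If G′ is transitive on Y, the same fixed point argument shows that K′ is transitive, and (4) has the same proof. All the spaces $E_F$ below are then finite-dimensional, and the results of the next section reduce to linear algebra. We therefore assume that G′ is not transitive.

## 6. The resolvent of the Casimir operator

As in the F-method of [KP], the problem now becomes one about ordinary differential equations with regular singularities. We shall show that the poles and the jump of their resolvent have ranks that are additive in the representation of G, whether or not it is unitary.

### 6.1. Outgoing solutions

Fix a finite-dimensional K′-module F, and write $E_F=\operatorname{Hom}_{K'}(F,E)$. This space is paired with $(E^\vee)_{F^\vee}$. Put

$$z_F=\max_{\sigma\subset F}\omega_\sigma,\qquad D=\mathbb C\setminus(-\infty,z_F],\qquad\nu_\sigma(z)=\sqrt{z-\omega_\sigma},$$

with $\operatorname{Re}\nu_\sigma>0$ on D.

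Let I be a principal series of G, realized on smooth sections of a bundle 𝒱 over Y. Let $L^2_h$ be the Sobolev space of order h, on which G acts continuously. Submodules of I are taken closed. We identify Harish-Chandra modules with their smooth globalizations; by the Casselman–Wallach theorem, this identification is exact.

A punctured tubular neighbourhood of Z has the form Σ×(0,ε], where Σ is the normal sphere bundle. It is a finite union of K′-orbits, so the space $B=C^\infty(\Sigma,\mathcal V)_F$ is finite-dimensional. Equivariant sections over the neighbourhood are B-valued functions of the distance r to Z.

The vector fields of 𝔤′ are analytic and tangent to Z. Hence Ω acts as a second order operator in $r\partial_r$, with coefficients analytic at r = 0.

Its indicial polynomial at $r^a$ is the action of Ω on sections over the normal bundle that are homogeneous of degree a. By Lemma 5.1, these sections form a sum of principal series of G′ with parameter ±(κa−ν₀). Here ν₀ depends affinely on the parameter of I, and is the same on all components of Z.

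The indicial polynomial is therefore $(\kappa a-\nu_0)^2+C$, where C is diagonalizable with eigenvalues among the $\omega_\sigma$, σ ⊂ F. The indicial roots of z−Ω are

$$a_\sigma^\pm(z)=\big(\nu_0\pm\nu_\sigma(z)\big)/\kappa .$$

Outside a discrete set of z, no root is an integer and no two roots differ by a nonzero integer. The method of Frobenius then gives a space of solutions, of dimension dim B, spanned by functions of the form $r^{a_\sigma^+}$ times an analytic function. We call these solutions *outgoing*. They extend across Z as distribution solutions, by analytic continuation in the exponent.

For smooth ψ, the distribution $r^a\psi$ is meromorphic in a with values in $L^2_h$, on the half-plane Re a + q/2 > h. So for z ∈ D, outgoing solutions and all their 𝔤′-derivatives lie in $L^2_h$, where

$$h=\operatorname{Re}\nu_0/\kappa+q/2. \tag{6.1}$$

Transposition replaces a by −q−a. The corresponding order for $I^\vee$ is therefore −h.

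We also use the following standard facts [Ro]. On each K′-type, Ω differs by a constant from Nelson's Laplacian of G′. It thus generates a semigroup $e^{t\Omega}$ on $(L^2_h)_F$, given by convolution with a heat kernel on G′. Smooth sections are dense in the space of G′-smooth vectors, and so form a core for Ω. By duality, when Re z is large, the equation (z−Ω)u = 0 has no nonzero distribution solution in $(L^2_h)_F$.

**Proposition 6.1.** *There is a meromorphic family of operators $R(z):I_F\to(L^2_h)_F$ on D with the following properties.*

1. *For generic z, the section u = R(z)v is the unique solution of (z−Ω)u = v that is smooth off Z and is, near Z, the sum of a smooth section and an outgoing solution.*
2. *R(z) continues meromorphically across the half-line $x<\min_{\sigma\subset F}\omega_\sigma$ from either side, with values in distributions.*
3. *For Re z large, $R(z)=\int_0^\infty e^{-tz}e^{t\Omega}\,dt$.*

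*Proof.* We first find a smooth solution near Z. Since no root is an integer, its Taylor coefficients in the normal variables are determined recursively, and are rational in z.

After subtracting a Taylor polynomial, we may assume that v vanishes to an order l exceeding the real parts of all roots. Variation of constants, integrating from r = 0, then gives a solution that is $O(r^l)$ together with its $r\partial_r$-derivatives. Two choices of l give solutions whose difference solves the homogeneous equation and has only integral powers below order l. That difference is zero. The local solution is thus independent of l, hence smooth, and it is meromorphic in z.

Add to it an unknown outgoing solution, parametrized by B. On the region r ≥ ε, Nelson's Laplacian is elliptic with scalar symbol. Solve the Dirichlet problem there, with the boundary values just obtained. The solution is meromorphic in z.

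Matching normal derivatives at r = ε gives a square linear system on B. An element of its kernel gives an eigen-distribution in $(L_h^2)_F$, so the determinant is nonzero for Re z large. Cramer's rule gives (1). The same construction, with $\nu_\sigma(z)$ continued analytically, gives (2). Statement (3) follows from uniqueness of solutions in $(L_h^2)_F$. ∎

We say that z is *generic* if it avoids all the discrete exceptional sets in this construction. This is an open condition on z and the parameter of I jointly. Where it holds, R is holomorphic in both.

By (3) and analytic continuation, the transpose of R(z) is the resolvent $R^\vee(z)$ of $I^\vee$. For the same reason, $\langle R(z)v,v'\rangle=0$ when v lies in a submodule and v′ annihilates that submodule. So R(z) defines a meromorphic bilinear form on $E_F\times(E^\vee)_{F^\vee}$ for every subquotient E of I. This form is determined by the matrix coefficients of E, and hence does not depend on the realization of E.

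### 6.2. Poles

For z₀ ∈ D, let $d_F(E,z_0)$ be the rank of the residue of this form at z₀.

**Proposition 6.2.** *The number $d_F(E,z_0)$ is finite, and is additive in short exact sequences of subquotients of I.*

*Proof.* Let P be the residue of R(z) at z₀. Its image is killed by a power of z₀−Ω and lies in $(L^2_h)_F$. Solutions of that equation are analytic off Z and satisfy an ordinary differential equation near Z. Those supported on Z have bounded order. Thus P has finite rank.

The transpose of P takes values in $L^2_{-h}$. Hence P extends to a bounded operator on $(L^2_h)_F$.

Let u be a G′-smooth vector of $(L^2_h)_F$. Approximating u by smooth sections gives

$$\langle(z-\Omega)u,R^\vee(z)v'\rangle=\langle u,v'\rangle .$$

If u is moreover a generalized eigenvector of Ω with eigenvalue z₁, it follows that

$$\langle u,R^\vee(z)v'\rangle=\sum_{j\ge0}(z-z_1)^{-j-1}\langle(\Omega-z_1)^ju,v'\rangle .$$

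So Pu = u if z₁ = z₀, and Pu = 0 otherwise. The image of P consists of such vectors. The residues at the various poles are therefore mutually annihilating projections.

For a submodule E ⊂ I, let $\overline E$ be its closure in $L_h^2$. Since K acts continuously on $L^2_h$, approximation by K-finite vectors shows that $\overline E$ is the full annihilator of $E^\perp$ in $L^2_h$. Hence P preserves $\overline E_F$, and

$$d_F(E_1/E_2,z_0)=\dim P(\overline{E_1})_F-\dim P(\overline{E_2})_F .$$

Additivity follows. ∎

By the subrepresentation theorem, $d_F(\cdot,z_0)$ extends to an additive function on all Harish-Chandra modules.

**Fact 6.3** ([AS, HP]). *Let τ be a discrete series of G′, with Casimir eigenvalue $z_\tau$. There are K′-modules $F^\pm$, and Dirac operators $U_{F^\pm}\to U_{F^\mp}$ on every (𝔤′,K′)-module U, whose square is $z_\tau-\Omega$.*

*The index $\dim U_{F^+}-\dim U_{F^-}$ is 1 for U = τ. It is 0 for every other irreducible tempered representation, and for every principal series.*

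*If U is irreducible unitary with $U_{F^+\oplus F^-}\ne0$, then $\Omega\le z_\tau$ on U. Equality holds only if U has the infinitesimal character of τ.*

When G′ has discrete series it has a real root, so every I(σ,0) has singular infinitesimal character. Hence $z_\tau>z_{F^\pm}$, and we may define

$$e_E(\tau)=d_{F^+}(E,z_\tau)-d_{F^-}(E,z_\tau). \tag{6.2}$$

Consider a family $E(s)=\operatorname{Ind}_Q^G(\delta\otimes e^{s\lambda})$, s ∈ ℂ, with δ irreducible and tempered. Embed δ in a principal series. Induction in stages embeds E(s) in a principal series I(s) of G. In the compact picture, the underlying subspace does not depend on s.

**Proposition 6.4.** *The number $e_{E(s)}(\tau)$ is independent of s.*

*Proof.* Fix s₀, take h as in (6.1) for s₀, and choose a small circle of generic points around $z_\tau$. For s near s₀ and z in the enclosed disc, R and $R^\vee$ still take values in $L^2_h$ and $L^2_{-h}$.

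Let $P_s$ be the sum of the residues of R inside the circle, for $F=F^+$ or $F^-$. By the preceding proof it is a projection of finite rank. For smooth v and v′, the vectors $P_sv$ and ${}^tP_sv'$ are holomorphic in s.

We claim that $P_s$ is continuous in operator norm. Its rank is bounded, because the sets {rank $P_s$ ≤ j} are analytic and one of them is uncountable. Choose vectors $P_sv_i$ that form a basis of the image for generic s. If they are dependent at s₀, replace one of them by the vanishing linear combination divided by s−s₀.

After finitely many such steps, we obtain independent holomorphic vectors $u_i(s)\in L^2_h$ whose span contains the image of $P_s$. Choose smooth vectors $u_i'(s)$ dual to them and holomorphic in s. Then

$$P_s=\sum_iu_i(s)\otimes{}^tP_su_i'(s),$$

which proves the claim. The rank of $P_s$ on the fixed closed subspace $\overline{E(s)}_F$ is consequently constant near s₀.

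The Dirac operators commute with R(z) for Re z large, by uniqueness, and hence for all z. At a pole $z\ne z_\tau$ they therefore identify the images of the residues for $F^+$ and $F^-$. So the difference of the two locally constant ranks is $e_{E(s)}(\tau)$. ∎

### 6.3. The jump across the continuous spectrum

For generic $x<\min_{\sigma\subset F}\omega_\sigma$, put $T(x)=R(x+i0)-R(x-i0)$.

**Proposition 6.5.** *For every Harish-Chandra module E and all but countably many such x, the operator x−Ω is injective on the smooth globalization $E_F$, with cokernel of constant finite dimension $r_F(E)$. Moreover:*

1. *$r_F$ is additive.*
2. *If E ⊂ I, then $r_F(E)$ is the generic rank of T(x) on $E_F$.*
3. *$r_F(E(s))$ is independent of s.*

*Proof.* If u is smooth, uniqueness gives R(x±i0)(x−Ω)u = u. So x−Ω is injective on $I_F$, and T(x) kills its image.

Conversely, suppose that T(x)v = 0. Then u = R(x+i0)v is outgoing for both continuations. The two continuations interchange the roots $a^+_\sigma$ and $a^-_\sigma$, and these two sets of roots are disjoint modulo ℤ. Hence u is smooth. If v lies in a submodule E, then u annihilates $E^\perp$ and so lies in E. Thus

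$$\ker T(x)|_{E_F}=(x-\Omega)E_F . \tag{6.3}$$

We next show that T(x) has rank dim B on $I_F$. By uniqueness, the eigen-distribution T(x)v is determined by its component that is outgoing for x−i0. Every such component occurs. To see this, take v = (x−Ω)(χu), where u is outgoing for x−i0 and χ is a cutoff equal to 1 near Z.

The rank of T(x) on $E_F$ is constant outside a countable set, by analyticity. So (6.3) proves the first assertion for submodules of principal series, and also (2). The subrepresentation theorem and the snake lemma give the first assertion in general, together with (1).

For irreducible E, transposition and (2) give $r_F(E)=r_{F^\vee}(E^\vee)$. By additivity this holds for all E. Therefore

$$r_F(E(s))+r_{F^\vee}(E(s)^\perp)=\dim B .$$

By (2), both terms are lower semicontinuous in s. Both are thus constant. ∎

### 6.4. Proof of Theorem C

Let π be irreducible and unitary, and identify $V^\vee$ with the complex conjugate of V. For Re z large, Proposition 6.1(3) shows that the form defined by R(z) is the resolvent form of the self-adjoint operator Ω on the Hilbert space $\pi_F$. By analytic continuation, the two forms agree on both open half-planes.

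By the spectral theorem, $d_F(V,z_0)$ is then the dimension of the z₀-eigenspace in $\pi_F$. By Stone's formula, T(x) is a nonzero constant multiple of the spectral density. So $r_F(V)$ is the spectral multiplicity of Ω at almost every $x<\min_{\sigma\subset F}\omega_\sigma$. Comparing with (1.1), we get

$$r_F(V)=\sum_\sigma m_\pi(\sigma)[F:\sigma],\qquad e_V(\tau)=\sum_{\tau'}m_\pi(\tau')\big(\dim\tau'_{F^+}-\dim\tau'_{F^-}\big). \tag{6.4}$$

Together with Theorem A and Lemma 5.1(4), this shows that all multiplicities in (1.1) are finite.

A w-invariant function m on $\widehat M$ is determined by the sums $\sum_\sigma m(\sigma)[F:\sigma]$. Indeed, a lowest K′-type of I(σ,0) contains σ and wσ, and otherwise only M-types whose infinitesimal character is strictly shorter [Vo, Chapter 6]. One concludes by induction on that length.

Now write the character of an arbitrary E as $\sum n_j[\operatorname{Ind}_{Q_j}^G(\delta_j\otimes e^{\lambda_j})]$, using the Langlands classification. Put $\pi_j=\operatorname{Ind}_{Q_j}^G(\delta_j\otimes1)$. The restriction of $\pi_j$ to G′ is tempered. Propositions 6.2, 6.4 and 6.5, with (6.4) and Fact 6.3, give

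$$e_E(\tau)=\sum_jn_jm_{\pi_j}(\tau),\qquad r_F(E)=\sum_\sigma\Big(\sum_jn_jm_{\pi_j}(\sigma)\Big)[F:\sigma].$$

Define $m_E(\sigma)$ to be the inner sum. By the preceding paragraph, it does not depend on the chosen expression for the character, and $m_V(\sigma)=m_\pi(\sigma)$. This proves the existence of the two functions. Their uniqueness is clear.

Finally, expand $\sum m_\pi(\tau)[\tau]$ in the basis formed by the irreducible tempered representations and the I(σ,ν) with Re ν > 0. By Fact 6.3 and (6.4), the coefficient of a discrete series τ is $e_V(\tau)$.

Define $c_U(\sigma,\nu)$ for G′-modules U by (1.2), and let Re ν > 0. This function vanishes on tempered modules. By (2.1), it gives the coefficient of I(σ,ν) in U. Theorem A(3) gives

$$c_\pi(\sigma,\nu)=\sum_\tau m_\pi(\tau)\,c_\tau(\sigma,\nu), \tag{6.5}$$

and (1.3) follows. ∎

Note that (6.5) also holds for Re ν = 0, unless ν = 0 and σ is critical.

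*Remark 6.5.* If E has finite K′-multiplicities, the definitions give $m_E=0$ and $e_E(\tau)=\dim E_{F^+}-\dim E_{F^-}$.

For SU(n+1,1) ⊃ S(U(m+1,1)×U(n−m)), this applies to the modules of holomorphic sections 𝒪(G/K,𝒱) studied in [KP]. Their characters on the compact Cartan subgroup span those of all modules. Together with the principal series, they therefore span the rational Grothendieck group. For these pairs, the only analytic input that Theorem C needs is the Plancherel theorem for G′.

## 7. The restriction SO₀(n+1,1) ↓ SO₀(n,1)

Let n ≥ 2, so that K′ = SO(n) and M = SO(n−1). For a partition λ with p < n/2 nonzero rows, let $V_\lambda$ be the corresponding representation of SO(n). The unitary dual of G consists of the following representations [Hi, Co].

- The unitary principal series.
- The complementary series $I_G(V_\lambda,s)$, for 0 < s < n/2−p.
- The Langlands quotients $U_n(\lambda)$ of $I_G(V_\lambda,n/2-p)$. Their K-types have at most p rows.
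- For n = 2ℓ+1, the discrete series $D^\pm_\Lambda$. These have the infinitesimal character of the finite-dimensional representation of highest weight $\Lambda=(\Lambda_0,\dots,\Lambda_\ell)$.

An M-type is critical exactly when it has fewer than (n−1)/2 rows. If μ has (n−1)/2 rows, we put $U_{n-1}(\mu)=I(\mu,0)$. We write μ ≺ λ if

$$\lambda_1\ge\mu_1\ge\lambda_2\ge\dots\ge\lambda_p\ge\mu_p\ge0 .$$

**Theorem 7.1.** *The nontrivial irreducible unitary representations of G restrict to G′ as follows.*

1. $I_G(\varsigma,iy)|_{G'}\simeq L^2(G'/K',\varsigma)\oplus L^2(G'/K',w\varsigma)$.
2. *For the complementary series,*
$$I_G(V_\lambda,s)|_{G'}\simeq\bigoplus_{\sigma\subset V_\lambda}\Big(2\,\mathcal I(\sigma)\oplus\bigoplus_{0\le k<s-\frac12}I(\sigma,s-\tfrac12-k)\Big).$$
3. *For p ≥ 1,*
$$U_n(\lambda)|_{G'}\simeq\bigoplus_{\substack{\mu\prec\lambda\\ \mu_p\ge1}}U_{n-1}(\mu)\ \oplus\bigoplus_{\substack{\mu\prec\lambda\\ \mu_p=0}}\Big(2\,\mathcal I(\mu)\oplus\bigoplus_{0\le k<\frac{n-1}2-p}I(\mu,\tfrac{n-1}2-p-k)\Big).$$
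4. *$D^\pm_\Lambda|_{G'}\simeq\bigoplus\mathcal I(\sigma)$, where the sum is over*
$$\Lambda_0\ge\sigma_1-1\ge\Lambda_1\ge\dots\ge\Lambda_{\ell-1}\ge|\sigma_\ell|-1\ge\Lambda_\ell .$$

The tempered cases (1) and (4) are known, and are included to complete the list. The results of [MO, We] correspond to $\lambda=(1^p)$.

*Proof.* The complement of Z in Y = Sⁿ consists of two hemispheres, each isomorphic to G′/K′. This gives (1).

The group G′ has discrete series only for even n, and then all their K′-types have n/2 nonzero rows. So no discrete series occurs in $L^2(G'/K',V_\lambda)$ or in $U_n(\lambda)$. Statement (2) now follows from (1) and Theorem B.

*The continuous spectrum in (3) and (4).* Put ℓ = [n/2], and take $\Lambda_\ell=0$ if n is even. For i < n/2, let $\varsigma_i$ have highest weight

$$(\Lambda_0+1,\dots,\Lambda_{i-1}+1,\Lambda_{i+1},\dots,\Lambda_\ell).$$

The known composition series [Co] are

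$$[I_G(\varsigma_i,\Lambda_i+n/2-i)]=[E_i]+[E_{i+1}]. \tag{7.1}$$

Here E₀ is finite-dimensional and the last term of the chain is tempered. For odd n, the last term is $D^+_\Lambda\oplus D^-_\Lambda$.

Divide the M-types of $\varsigma_i$ into the set $B_i^-$ on which $|\sigma_i|\le\Lambda_i$, and its complement $B_i^+$. For i = 0, take $B_0^-=\emptyset$. The interlacing rule gives $B_i^+=B_{i+1}^-$.

By (1) and Theorem C, $m_{E_i}(\sigma)+m_{E_{i+1}}(\sigma)=2[\varsigma_i:\sigma]$. Since $m_{E_0}=0$, induction shows that $m_{E_{i+1}}$ is 2 on $B_i^+$ and 0 elsewhere.

For $\Lambda=(\lambda_1-1,\dots,\lambda_p-1,0,\dots,0)$ we have $E_p=U_n(\lambda)$. This gives the continuous part of (3).

The two discrete series are interchanged by a reflection that centralizes G′. So each contains $\mathcal I(\sigma)$ once, for $\sigma\in B_\ell^+$. By (2.1), tempered representations of G have only exponents with Re ν ≤ −1/2. Theorem A now gives (4).

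*The discrete spectrum in (3).* Modulo tempered representations, (7.1) gives

$$[U_n(\lambda)]\equiv\sum_{p+j<n/2}(-1)^j\,[I_G(V_{(\lambda,1^j)},n/2-p-j)]. \tag{7.2}$$

By (2.1), with ρ = (n−1)/2, the last sum in (1.3) is therefore

$$\sum_{\substack{j,k\ge0\\ p+j+k<\rho}}(-1)^j\sum_{\mu'\prec(\lambda,1^j)}[I(\mu',\rho-p-j-k)].$$

Partitions μ ≺ λ with $\mu_p=0$ occur only for j = 0. They give the complementary series in (3).

Every other partition has the form $(\mu,1^i)$, with μ ≺ λ and $\mu_p\ge1$. It occurs for j = i and for j = i+1. These two contributions cancel, except for the term $(-1)^i[I((\mu,1^i),\rho-p-i)]$. By (7.2) for G′, the sum of these terms over i is $[U_{n-1}(\mu)]$ modulo tempered representations. This determines the non-tempered summands.

It remains to consider τ ∈ 𝒯. All exponents of $U_n(\lambda)$ are real, so only ν = 0 matters. If p < ρ, all M-types that occur are critical, and (2.2) and Theorem A(2) show that no such summand occurs.

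If p = ρ, there is no positive exponent, and $J_0(U_n(\lambda))\simeq V_\lambda|_M$. Theorem A then gives one copy of I(μ,0) for each μ ≺ λ with $\mu_p\ge1$, and nothing else. ∎

## 8. Tensor products of complementary series

Now let G′ = SO₀(n+1,1), embedded diagonally in G = G′×G′. Thus M = SO(n) and ρ = n/2.

**Theorem 8.1.** *For any two complementary series I(σ₁,s₁) and I(σ₂,s₂) of G′, with s₁, s₂ > 0,*

$$I(\sigma_1,s_1)\otimes I(\sigma_2,s_2)\simeq\big(I(\sigma_1,0)\otimes I(\sigma_2,0)\big)\ \oplus\bigoplus_{0\le k<s_1+s_2-\frac n2}I\big(\sigma_1\otimes\sigma_2\otimes S^k(\mathbb C^n),\ s_1+s_2-\tfrac n2-k\big).$$

By Mackey theory, the first summand is $L^2(G'/MA,\sigma_1\otimes\sigma_2)$. For n = 1 we recover the result of Pukánszky and Repka. For n ≥ 3, non-spherical complementary series can occur even when both factors are spherical.

*Proof.* Let π be the outer tensor product. Its Jacquet module is the tensor product of those of the two factors. By (2.1),

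$$\sum c_\pi(\sigma,\nu)[\sigma]x^\nu=[\sigma_1\otimes\sigma_2]\,(x^{s_1}+x^{-s_1})(x^{s_2}+x^{-s_2})\sum_{k\ge0}[S^k(\mathbb C^n)]\,x^{-n/2-k}.$$

Let $\sigma_i$ have $p_i$ rows, so that $0<s_i<n/2-p_i$. The only nonnegative exponents are among the numbers $\nu_k=s_1+s_2-n/2-k$.

A constituent σ of $\sigma_1\otimes\sigma_2\otimes S^k(\mathbb C^n)$ has at most $p_1+p_2+k$ rows, and $\nu_k<n/2-p_1-p_2-k$. So if $\nu_k>0$, then $I(\sigma,\nu_k)$ is an irreducible complementary series. If $\nu_k=0$, then σ is critical.

Theorem C now gives the stated formula, up to discrete summands in 𝒯. Those with ν ≠ 0 or with non-critical σ are excluded by (6.5) on the imaginary axis. The space $J_0(\pi)$ consists of products of Taylor coefficients, so H acts semisimply on it. Theorem A(2) therefore excludes the remaining ones.

The representation I(σ₁,0)⊗I(σ₂,0) has no summand in 𝒯 either, since all its exponents are negative. ∎
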